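\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pbox}{\ensuremath{(\mathcal P)}}
\newcommand{\Dep}{\operatorname{Dep}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{An Effective Speed Criterion\\ for Random Walk in Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a gap in the possible rates of escape of random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\ge4$. For some $\varepsilon=\varepsilon(d)>0$, either Sznitman's condition $(T)$ holds, so that the walk has a non-zero velocity and Gaussian fluctuations, or almost surely the walk travels less than $n^{1-\varepsilon}$ in $n$ steps, for all large $n$. No transience, symmetry or smallness of the disorder is assumed.

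The dichotomy is effective. Condition $(T)$ holds as soon as, for a single $n$ above a threshold depending only on the dimension and the ellipticity constant, distance $n^{1-\varepsilon}$ is reached by time $n$ with probability at least $\exp\{-n^{1/3}\}$. It also follows that the velocity vanishes at a H\"older rate at the boundary of the ballistic phase.
\end{abstract}

\section{Introduction and statement of the main result Theorem \ref{thm:main} (Almost linear displacement is enough)}

\subsection{Introduction}

Random walk in random environment (RWRE) is a basic model for motion in a disordered medium. Transition probabilities are attached at random to the sites of $\Z^d$, and they stay fixed while a particle moves according to them. One of the first things to ask is how far the particle gets in $n$ steps.

In dimension one there are many possible answers. Even for independent and uniformly elliptic transition probabilities, the displacement can be of order $n^\alpha$ for any $\alpha\in(0,1)$, or of order $n/\ln n$; see Kesten, Kozlov and Spitzer \cite{KKS}. This variety is caused by traps which the walk cannot go around. In higher dimensions one expects only two regimes, a linear one and a diffusive one.

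The linear regime is well understood under Sznitman's condition $(T)$, and there are effective criteria for that condition, meaning criteria which involve only a finite part of the lattice. They all require that the walk be unlikely to move against some preferred direction. About walks with zero velocity far less is known. Diffusive behaviour has been proved in special classes, such as balanced environments (Lawler \cite{La}) and small isotropic perturbations of simple random walk (Bricmont and Kupiainen \cite{BK}). For a general law with zero velocity, we know of no bound in the literature on the displacement that improves on $o(n)$. The purpose of this paper is to separate the two regimes by a power of $n$ when $d\ge4$, and to do so at a finite time.

\subsection{Basic notation and known results}

We write $\|\cdot\|$ for the maximum norm and $e_1,\dots,e_d$ for the canonical basis. The $2d$ vectors $\pm e_i$ are called \emph{directions}. Fix $\kappa>0$, let $\mathcal M_\kappa$ be the set of probability vectors indexed by the directions whose entries are all at least $\kappa$, and put $\Omega:=(\mathcal M_\kappa)^{\Z^d}$. For $\omega\in\Omega$, the \emph{quenched law} $P_{x,\omega}$ is that of the Markov chain $(X_n)$ which starts at $x$ and jumps from $z$ to $z+e$ with probability $\omega(z,e)$. Our standing assumptions on the law $\P$ of the environment are the following.
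\begin{enumerate}[leftmargin=4em]
\item[\bf(IID)] $\P=\mu^{\otimes\Z^d}$ for some one-site law $\mu$.
\item[\bf(UE)] $\mu$ is carried by $\mathcal M_\kappa$.
\end{enumerate}
The \emph{averaged law} is $P_x:=\int P_{x,\omega}\,\P(\mathrm d\omega)$, and the same symbol is used for the joint law of environment and walk. We set
\[
X_n^*:=\max_{k\le n}\|X_k\|,\qquad H^e_k:=\inf\{n\ge0:X_n\cdot e=k\},\qquad H_k:=H^{e_1}_k .
\]

For a unit vector $l$, \emph{condition $(T)|l$} of Sznitman \cite{Sz01,Sz02} requires that for all $b>0$ and all $l'$ close to $l$, the $P_0$-probability of entering $\{x\cdot l'<-bL\}$ before $\{x\cdot l'>L\}$ decays exponentially in $L$. Berger, Drewitz and Ram\'irez \cite{BDR} introduced a polynomial condition on a single box. We only need it for coordinate directions and one exponent.

\begin{definition}[\cite{BDR}]\label{def:P}
Let $N$ be an even integer and
\[
\mathcal D_N:=\{y\in\Z^d:\ -N/2<y\cdot e_1<N,\ |y\cdot e_i|<25N^3\text{ for }2\le i\le d\}.
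\]
\emph{Condition $\Pbox$ holds in direction $e_1$ at scale $N$} if, for every $x$ with $N/3\le x\cdot e_1<N$ and $|x\cdot e_i|<N^3$ for $2\le i\le d$, the $P_x$-probability that the walk does not leave $\mathcal D_N$ through $\{y\cdot e_1=N\}$ is less than $N^{-15d-6}$. The other directions are treated by applying a lattice isometry.
\end{definition}

\begin{theorem}[\cite{BDR}, \cite{GR}, \cite{Sz01}]\label{thm:known}
Let $d\ge2$ and assume {\bf(IID)} and {\bf(UE)}.
\begin{enumerate}
\item There is $c_0=c_0(d,\kappa)$ such that $\Pbox$ in direction $e$ at some scale $N>c_0$ implies $(T)|e$.
\item Under $(T)|l$, the ratio $X_n/n$ converges $P_0$-a.s.\ to a deterministic non-zero vector, and the averaged invariance principle holds.
\end{enumerate}
\end{theorem}

In (a), the step from $\Pbox$ to stretched exponential decay is the main result of \cite{BDR}, and the step from there to $(T)$ is due to Guerra and Ram\'irez \cite{GR}. A preprint of Guerra \cite{Gu} lowers the polynomial degree that is needed to any number above $d-1$.

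Two long-standing qualitative questions have been answered in recent preprints of OpenAI. The directional zero-one law, known for $d=2$ from Zerner and Merkl \cite{ZM}, is proved for $d\ge3$ in \cite{OA1}. By Sznitman and Zerner \cite{SZ} and Zerner \cite{Ze}, it follows that $X_n/n$ always has a deterministic limit. By \cite{OA2}, directional transience forces this limit to be non-zero. These results give no rate when the limit is zero, and they do not exclude a displacement of order $n/\ln n$ for a walk which is not directionally transient. We do not use them.

\subsection{Main result}

\begin{theorem}[Almost linear displacement is enough]\label{thm:main}
Let $d\ge4$. There are constants $K=K(d)$ and $c_1=c_1(d,\kappa)>0$ such that, for every law satisfying {\bf(IID)} and {\bf(UE)}, exactly one of the following holds.
\begin{enumerate}
\item Condition $(T)|e$ is satisfied for some direction $e$.
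\item For all $n\in\N$ and all $v\in(0,1]$,
\begin{equation}\label{eq:main}
P_0\big(X_n^*\ge vn\big)\le 4d\exp\{-c_1v^Kn\}.
\end{equation}
\end{enumerate}
\end{theorem}

The constants do not depend on the law, so a single violation of \eqref{eq:main} proves $(T)$. This yields an effective criterion which involves no direction and no upper bound on any exit probability.

\begin{corollary}[Speed criterion and speed gap]\label{cor:crit}
Let $d\ge4$ and $\varepsilon:=1/(2K)$. There is $n_0=n_0(d,\kappa)$ such that, under {\bf(IID)} and {\bf(UE)}, the following are equivalent.
\begin{enumerate}
\item $(T)|l$ holds for some $l$.
\item $P_0(X^*_n\ge n^{1-\varepsilon})\ge\exp\{-n^{1/3}\}$ for at least one $n\ge n_0$.
\item $P_0(X^*_n\ge n^{1-\varepsilon}\text{ for infinitely many }n)>0$.
\end{enumerate}
\end{corollary}

The proof also bounds the scale at which $\Pbox$ sets in, and the size of a perturbation which a ballistic law can tolerate, in terms of the speed alone.

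\begin{corollary}[Scale and stability]\label{cor:stab}
Let $d\ge4$. There is $c_2=c_2(d,\kappa)>0$ with the following property. Suppose that $\mu$ has a deterministic limiting velocity of norm $v>0$. Then every law on $\mathcal M_\kappa$ within total variation distance $c_2v^K$ of $\mu$ satisfies $\Pbox$ at a scale $N\in(c_0,\,c_2^{-1}v^{-K}]$, and hence $(T)$.

Consequently, a law at distance $\delta$ from the set of laws on $\mathcal M_\kappa$ with zero velocity has speed at most $(\delta/c_2)^{1/K}$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item When $(T)$ fails, \eqref{eq:main} shows that the averaged large deviation rate function of Varadhan \cite{Va} is at least $c_1\|x\|^K$ at $x$.
\item We do not prove the theorem for $d=2,3$. The dimension enters through the exponent $(d-1)/2$ behind Lemma \ref{lem:kinks}(c), which has to exceed $1$. The value of $K$ produced by the proof is very large; diffusive behaviour would correspond to $K=2$.
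\end{enumerate}
\end{remark}

The difficulty is that a walk which is only known to be fast has no regeneration structure. It may cross every hyperplane many times, and its speed may depend on an atypical environment left behind by its own past. We show that a fast walk forces the probability of crossing a slab of width $s$ \emph{without} backtracking to be at least about $s^{-1/2}$. Such crossings have about $s^{1/2}$ independent pieces, so their endpoints are spread over $s^{(d-1)/4}$ sites. On the other hand, the trail of a fast walk can disturb them only for about $s^{1/2}$ starting points in each hyperplane. For $d\ge4$ the first number is the larger one. If two opposite directions were fast, the walk would therefore turn around more often than its time budget allows. Once fast backtracking has been excluded, crossings without backtracking become likely enough to verify $\Pbox$.

Several ingredients are borrowed. Lemma \ref{lem:resample} is the telescoping argument of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, with the walk in the role of the decision tree; see Hutchcroft \cite{Hu} for a related use of their inequality to control a volume. The decomposition into irreducible bridges goes back to Kesten \cite{Ke}, and for RWRE it is the regeneration structure of \cite{SZ}. Duminil-Copin and Hammond \cite{DCH} extract renewal points from positive speed for self-avoiding walk, by a different method. The transversal spreading of regeneration pieces in high dimension is exploited by Berger \cite{Be} and by Berger and Zeitouni \cite{BZ}. The factorisation \eqref{eq:factor} for disjoint paths is also central in \cite{ZM} and \cite{OA1}.

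\subsection{Some further notation}\label{sec:not}

The letters $C$ and $c$ stand for positive constants which depend only on $d$ and $\kappa$ and may change between occurrences. The parameter $\Lambda$ is always an integer, and ``$\Lambda$ large'' refers to a threshold depending only on $d$ and $\kappa$. From now on $d\ge4$, and {\bf(IID)} and {\bf(UE)} are in force.

The \emph{height} of a site $x$ is $x\cdot e_1$. For a nearest neighbour path $\gamma=(\gamma_0,\dots,\gamma_t)$ we write $|\gamma|:=t$ for its length, $\Dep(\gamma):=\{\gamma_0,\dots,\gamma_{t-1}\}$ for its set of departure sites, and
\[
P_\omega(\gamma):=\prod_{i<t}\omega(\gamma_i,\gamma_{i+1}-\gamma_i),\qquad W(\gamma):=\E P_\omega(\gamma).
\]
We call $W(\gamma)$ the \emph{weight} of $\gamma$; the weight of a set of paths is the sum of their weights. For a concatenation one has
\begin{equation}\label{eq:factor}
W(\gamma\gamma')=W(\gamma)W(\gamma')\qquad\text{if }\Dep(\gamma)\cap\Dep(\gamma')=\emptyset .
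\end{equation}

For $\xi\in\Omega$, let $P^\xi$ be the joint law of $\omega$, chosen according to $\P$, and of a walk from $0$ which uses $\xi$ at negative heights and $\omega$ elsewhere. Before time $H_k$, $k\ge0$, the walk has not used any site of height at least $k$. This gives the \emph{restart property}: under $P_0$ or $P^\xi$, given the path up to $H_k<\infty$ and the environment below height $k$, the walk $X_{H_k+\cdot}-X_{H_k}$ has law $P^{\xi'}$ for some $\xi'\in\Omega$.

A \emph{bridge} is a path with
\[
\gamma_0\cdot e_1\le\gamma_i\cdot e_1<\gamma_{|\gamma|}\cdot e_1\qquad\text{for all }i<|\gamma| ,
\]
and its \emph{span} is the height difference of its endpoints. Paths of length $0$ count as bridges. \emph{Downward bridges} are defined with $-e_1$ in place of $e_1$. No bridge from $0$ extends another one of the same span, so those of a given span have total weight at most $1$. The bridges from $0$ of span $h$ and length at most $n$ have total weight
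\[
\beta(h,n):=P_0(H_h<H_{-1},\ H_h\le n).
\]

A bridge of positive length is \emph{irreducible} if it is not a concatenation of two such bridges. Every bridge factors uniquely into irreducible ones, its \emph{pieces}, and by \eqref{eq:factor} its weight is the product of theirs. A \emph{kink} is a piece of the form $(x,\,x+e,\,x+e+e_1)$ with $e\perp e_1$. A bridge with $j$ pieces is \emph{rich} if at least $\kappa^2j$ of them are kinks, and \emph{poor} otherwise. Two bridges from $0$ are in the same \emph{class} if their sequences of pieces, taken up to translation, differ only in the directions $e$ of the kinks. Length, span and the sequence of heights are constant on a class.

Finally, for $T\ge2$ we define
\[
B^\omega_T(x,y):=\sum_{\text{bridges }\gamma\text{ from }x\text{ to }y}e^{-|\gamma|/T}P_\omega(\gamma),\qquad
b_T(y):=\E B_T^\omega(0,y),\qquad U_T:=\sum_yb_T(y).
\]
We refer to $e^{-|\gamma|/T}W(\gamma)$ as the \emph{discounted weight} of $\gamma$. If $f_T$ denotes the total discounted weight of the irreducible bridges from $0$, then
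\begin{equation}\label{eq:U}
\sum_yB^\omega_T(x,y)\le\sum_{t\ge0}e^{-t/T}\le2T,\qquad U_T=\sum_{j\ge0}f_T^j,\qquad f_T=1-U_T^{-1}.
\end{equation}

\section{Proof of Theorem \ref{thm:main} (Almost linear displacement is enough)}

Subsection \ref{sec:aux} contains three elementary lemmas and the statements of the two main propositions. In Subsection \ref{sec:deduce} we deduce the results of the introduction from them.

\subsection{Auxiliary results (Propositions \ref{prop:opposite} and \ref{prop:bridgesP})}\label{sec:aux}

\begin{definition}
The direction $e_1$ is \emph{$(\Lambda,L)$-fast} if for every integer $1\le s\le L$ there is $\xi\in\Omega$ with
\[
P^\xi(H_s\le\Lambda s)>1/2 .
\]
The other directions are treated by applying a lattice isometry.
\end{definition}

\begin{lemma}\label{lem:slow}
If $e$ is not $(\Lambda,L)$-fast, then $P_0(H^e_h\le\Lambda h/8)\le2\exp\{-h/(8L)\}$ for all $h\in\N$.
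\end{lemma}

\begin{proof}
Take $e=e_1$, and let $s\le L$ be such that $P^\xi(H_s\le\Lambda s)\le1/2$ for all $\xi$. We may assume $h\ge L$, since otherwise the bound exceeds $1$. Put $j:=\lfloor h/s\rfloor$. By the restart property, each of the increments $H_{is}-H_{(i-1)s}$, $1\le i\le j$, exceeds $\Lambda s$ with conditional probability at least $1/2$, given the previous ones. If $H_h\le\Lambda h/8\le j\Lambda s/4$, then at most $j/4$ of them do. By Hoeffding's inequality this has probability at most $e^{-j/8}$, and $j\ge h/L-1$.
\end{proof}

\begin{lemma}\label{lem:extract}
Suppose that, with $P^\xi$-probability at least $p$, there is a time $t\le m$ at which the walk is at a non-negative height and begins a bridge of span $h$ and length at most $n$. Then $\beta(h,n)\ge p\,(2m+1)^{-d-1}$.
\end{lemma}

\begin{proof}
For given $t$ and $x$, apply the quenched Markov property and bound the quenched probability of $\{X_t=x\}$ by $1$. The probability that such a bridge begins at $x$ at time $t$ is then at most $\beta(h,n)$. There are at most $(2m+1)^{d+1}$ pairs $(t,x)$.
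\end{proof}

\begin{lemma}\label{lem:kinks}
\begin{enumerate}
\item The bridges from $0$ with $j$ pieces have total weight at most $1$.
\item The poor bridges from $0$ with $j$ pieces have total weight at most $e^{-\kappa^2j}$.
\item Let $\gamma$ be drawn from a class with probability proportional to $W$. If $k$ kinks are completed by time $t$, then $\gamma_t$ takes each value with probability at most $C(1+k)^{-3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Letting $T\to\infty$ in $f_T<1$ shows that the irreducible bridges have total weight at most $1$, which gives (a). The kinks have total weight at least $2(d-1)\kappa^2\ge6\kappa^2$. Inserting a factor $e^{-1}$ for each kink, we bound the weight in (b) by
\[
e^{\kappa^2j}\big(1-6\kappa^2(1-e^{-1})\big)^j\le e^{-\kappa^2j}.
\]
In (c), the directions of the kinks are independent, with law proportional to $\E\omega(0,e)\ge\kappa$. This law is a mixture in which the uniform law on the $2(d-1)$ transversal directions has coefficient $\kappa$. Outside an event of probability $e^{-ck}$, at least $\kappa k/2$ of the $k$ kinks use the uniform component. Conditioning on everything but their directions, we are left with a simple random walk on $\Z^{d-1}$, and $(d-1)/2\ge3/2$.
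\end{proof}

\begin{proposition}[Opposite directions are not both fast]\label{prop:opposite}
There is an integer $K_1=K_1(d)$ such that, for $\Lambda$ large, $e_1$ and $-e_1$ are not both $(\Lambda,\Lambda^{K_1})$-fast.
\end{proposition}

\begin{proposition}[Fast bridges imply $\Pbox$]\label{prop:bridgesP}
Let $\Lambda$ be large and $L=\Lambda^{430}$. If $\beta(L,\Lambda L)\ge1/\Lambda$, then $\Pbox$ holds in direction $e_1$ at a scale $N\in(c_0,L]$.
\end{proposition}

These are proved in Sections \ref{sec:opposite} and \ref{sec:bridgesP}, respectively.

\subsection{Proof of Theorem \ref{thm:main} (assuming Propositions \ref{prop:opposite} and \ref{prop:bridgesP})}\label{sec:deduce}

Put $a:=(2K_1+2)(d+1)+1$ and $K_0:=430a+1$.

\begin{lemma}\label{lem:fastP}
There is an integer $\Lambda_0=\Lambda_0(d,\kappa)$ such that, if $\Lambda\ge\Lambda_0$ and $e$ is $(\Lambda,\Lambda^{K_0})$-fast, then $\Pbox$ holds in direction $e$ at a scale $N\in(c_0,\Lambda^{K_0}]$.
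\end{lemma}

\begin{proof}
Take $e=e_1$, and set
\[
L:=\Lambda^{K_0},\qquad s:=\Lambda^{2K_1+1},\qquad \Lambda_1:=\Lambda^a,\qquad L_1:=\Lambda_1^{430}=L/\Lambda .
\]
The direction $e_1$ is in particular $(\Lambda^2,\Lambda^{2K_1})$-fast. By Proposition \ref{prop:opposite}, $-e_1$ is not, and Lemma \ref{lem:slow} gives
\begin{equation}\label{eq:slowdown}
P_0(H_{-s}\le\Lambda^2s/8)\le2e^{-\Lambda/8}.
\end{equation}

Choose $\xi$ with $P^\xi(H_L\le\Lambda L)>1/2$. For $0\le i<L/(2s)$, a \emph{descent of slab $i$} is a portion of the walk leading from height $(i+1)s$ to height $is$, with all intermediate heights strictly between the two. It does not use $\xi$. By \eqref{eq:slowdown} and a union bound over starting times and positions as in Lemma \ref{lem:extract}, the following event has $P^\xi$-probability at least $1/3$: one has $H_L\le\Lambda L$, and every descent before $H_L$ lasts longer than $\Lambda^2s/8$.

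Descents occupy disjoint time intervals. On this event, therefore, at most $8L/(\Lambda s)$ slabs are descended before $H_L$. In addition, at most $L/(8s)$ slabs have $H_{(i+1)s}-H_{is}>8\Lambda s$. So at least half of the slabs have neither property. Hence there is a deterministic $i$ such that, with probability at least $1/6$, one has $H_L\le\Lambda L$ and slab $i$ has neither property.

In that case the last visit to height $is$ before $H_L$ precedes $H_{(i+1)s}\le H_{is}+8\Lambda s$. One step after this visit, the walk begins a bridge of span $L-is-1\ge L_1$ and length at most $\Lambda L$. We cut this bridge when it reaches span $L_1$. The restart property at $H_{is}$ and Lemma \ref{lem:extract} then give
\[
\beta(L_1,\Lambda_1L_1)\ge\beta(L_1,\Lambda L)\ge\tfrac16(16\Lambda s+1)^{-d-1}\ge1/\Lambda_1 .
\]
It remains to apply Proposition \ref{prop:bridgesP} with $\Lambda_1$ in place of $\Lambda$.
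\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K:=K_0+1$. The two alternatives exclude each other by Theorem \ref{thm:known}(b). Suppose that (a) fails. Given $v$ and $n$, put $\Lambda:=\max\{\Lambda_0,\lceil8/v\rceil\}$ and $h:=\lceil vn\rceil$, so that $n\le\Lambda h/8$. By Lemma \ref{lem:fastP} and Theorem \ref{thm:known}(a), no direction is $(\Lambda,\Lambda^{K_0})$-fast. Lemma \ref{lem:slow} yields
\[
P_0(X_n^*\ge vn)\le\sum_eP_0(H^e_h\le\Lambda h/8)\le4d\exp\{-vn/(8\Lambda^{K_0})\}.
\]
Since $\Lambda\le C/v$, this is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
By Theorem \ref{thm:known}(b), (a) implies (b) and (c). If (a) fails, then \eqref{eq:main} with $v=n^{-\varepsilon}$ gives $P_0(X^*_n\ge n^{1-\varepsilon})\le4d\exp\{-c_1\sqrt n\}$. This excludes (b) for a suitable $n_0$, and it excludes (c) by the Borel--Cantelli lemma.
\end{proof}

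\begin{proof}[Proof of Corollary \ref{cor:stab}]
We may assume that the first coordinate of the velocity is $v$, so that $H_h/h\to1/v$ almost surely. For every $s$ there is $\xi$ with $P^\xi(H_s\le8s/v)>3/4$. Otherwise the restart property and the law of large numbers would give $\liminf_jH_{js}/(js)\ge2/v$.

Let $\Lambda:=\max\{\Lambda_0,\lceil8/v\rceil\}$ and $s\le\Lambda^{K_0}$. Up to time $\Lambda s$ the walk uses at most $\Lambda^K$ sites. Coupling their transition vectors in the order of first use, we see that changing $\mu$ by $\Lambda^{-K}/4$ in total variation changes $P^\xi(H_s\le\Lambda s)$ by at most $1/4$. Thus $e_1$ is $(\Lambda,\Lambda^{K_0})$-fast for the perturbed law, and Lemma \ref{lem:fastP} applies.
\end{proof}

\section{Proof of Proposition \ref{prop:opposite} (Opposite directions are not both fast)}\label{sec:opposite}

\subsection{Resampling and influences}

For $z\in\Z^d$, let $\omega^z$ be obtained from $\omega$ by replacing $\omega(z,\cdot)$ with an independent sample of $\mu$. The first lemma controls the effect of resampling the whole trail of the walk.

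\begin{lemma}\label{lem:resample}
Under $P^\xi$, let $\vartheta$ be a bounded stopping time of the walk and $A:=\{X_t:t<\vartheta\}$. Let $\mathcal A$ be generated by the path up to $\vartheta$ and the restriction of $\omega$ to $A$. Let $\omega^*$ agree with $\omega$ off $A$, and with an independent copy $\omega'$ of $\omega$ on $A$. Then $\omega^*$ has law $\P$ and is independent of $\mathcal A$. Moreover, for every bounded measurable $F$ on $\Omega$,
\[
E^\xi|F(\omega)-F(\omega^*)|\le\sum_zP^\xi(z\in A)\;\E|F(\omega)-F(\omega^z)|.
\]
\end{lemma}

\begin{proof}
Define $A_t$, $\mathcal A_t$ and $\omega_t$ in the same way as $A$, $\mathcal A$ and $\omega^*$, with $\vartheta\wedge t$ in place of $\vartheta$. The quenched probability of a path depends only on its departure sites. Hence, given $\mathcal A_t$, the values of $\omega$ off $A_t$ and all values of $\omega'$ are independent with law $\mu$. This proves the first assertion.

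We have $\omega_{t+1}=\omega_t$ unless $t<\vartheta$ and $X_t\notin A_t$. On the $\mathcal A_t$-measurable event $\{t<\vartheta,\ X_t=z\notin A_t\}$, the conditional law of $(\omega_t,\omega_{t+1})$ is that of $(\omega,\omega^z)$. Summing $E^\xi|F(\omega_t)-F(\omega_{t+1})|$ over $t$ gives the inequality.
\end{proof}

A bridge of length $T$ may use of the order of $T$ sites. Uniform ellipticity ensures that their total influence is nevertheless only of relative order $\sqrt T$, up to a logarithm. Put
\[
\iota_T(z):=\sum_y\E\big|B_T^\omega(0,y)-B_T^{\omega^z}(0,y)\big| .
\]

\begin{lemma}\label{lem:influence}
For all $T\ge2$ one has $\sum_z\iota_T(z)\le C\sqrt T\,(\ln T)\,U_T$.
\end{lemma}

\begin{proof}
Only endpoints $y$ of height $h\ge1$ contribute. Fix such a $y$ and an environment $\omega$. Let $\tau$ be the exit time from the slab $\Sigma:=\{0\le x\cdot e_1<h\}$, and put
\[
g(x):=E_{x,\omega}\big[e^{-\tau/T};X_\tau=y\big],\qquad G(x,z):=\sum_{t\ge0}e^{-t/T}P_{x,\omega}(X_t=z,\ t<\tau).
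\]
Then $g(0)=B^\omega_T(0,y)$, and $g>0$ on $\Sigma$. Consider the transformed chain
\[
\hat\omega(z,e):=e^{-1/T}\omega(z,e)\,g(z+e)/g(z),\qquad z\in\Sigma .
\]
Started at $0$, it follows a bridge $\gamma$ from $0$ to $y$ with probability $e^{-|\gamma|/T}P_\omega(\gamma)/g(0)$. Its Green function is $\hat G(z):=G(0,z)g(z)/g(0)$. Let $J(z)$ be the relative entropy of $\hat\omega(z,\cdot)$ with respect to $\omega(z,\cdot)$. Computing the relative entropy of the two path laws once directly and once step by step gives
\begin{equation}\label{eq:entropy}
\sum_{z\in\Sigma}\hat G(z)J(z)+\frac1T\sum_{z\in\Sigma}\hat G(z)=\ln\frac1{g(0)} .
\end{equation}

Now let $\tilde\omega\in\Omega$ differ from $\omega$ only at $z\in\Sigma$, and define $\tilde g$ and $\tilde G$ accordingly. The discounted probability $\phi(x)$ of reaching $z$ from $x$ before $\tau$ does not depend on $\omega(z,\cdot)$, and
\[
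G(0,z)=\phi(0)\Big/\sum_e\omega(z,e)\big(1-e^{-1/T}\phi(z+e)\big).
\]
Hence $\tilde G(0,z)\le G(0,z)/\kappa$. The resolvent identity reads
\begin{align*}
\tilde g(0)-g(0)&=\tilde G(0,z)\,e^{-1/T}\sum_e(\tilde\omega-\omega)(z,e)\,g(z+e)\\
&=\tilde G(0,z)\,g(z)\sum_e(\tilde\omega-\omega)(z,e)\Big(\frac{\hat\omega(z,e)}{\omega(z,e)}-1\Big).
\end{align*}
By Pinsker's inequality and {\bf(UE)}, it follows that $|\tilde g(0)-g(0)|\le Cg(0)\hat G(z)\sqrt{J(z)}$. Sites outside $\Sigma$ have no effect on $g(0)$. Cauchy--Schwarz and \eqref{eq:entropy} therefore give
\[
\sum_z\big|B^\omega_T(0,y)-B^{\omega^z}_T(0,y)\big|\le C\sqrt T\,g(0)\ln\frac1{g(0)} .
\]

By Jensen's inequality, $\sum_z\iota_T(z)\le C\sqrt T\sum_yb_T(y)\ln(1/b_T(y))$. We use $b\ln(q/b)\le q$ with $q=(1+\|y\|)^{-d-1}$ to bound the last sum by
\[
C+(d+1)\sum_yb_T(y)\ln(1+\|y\|).
\]
The terms with $\|y\|\le T^2$ contribute at most $CU_T\ln T$. The others contribute at most $C$, because $b_T(y)\le e^{-\|y\|/T}$. Since $U_T\ge1$, the lemma follows.
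\end{proof}

\subsection{A fast direction has many bridges}

\begin{lemma}\label{lem:entrance}
Let $s\ge8$ and $T=\Lambda s$. If $P^\xi(H_s\le T)>1/2$ for some $\xi$, then
\[
U_T\ge\frac{c\sqrt T}{\Lambda^3\ln T}.
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:resample} with $\vartheta:=H_s\wedge T$. Call a time $t<\vartheta$ \emph{admissible} if the height of $X_t$ is non-negative and $t$ is one of the first $8\Lambda$ visits to that height. Put
\[
Z:=\sum_{t\text{ admissible}}\ \sum_{t'\ge t}e^{-(t'-t)/T}\,\mathbf 1\{(X_t,\dots,X_{t'})\text{ is a bridge}\}.
\]

On $\{H_s\le T\}$, at most $s/8$ heights are visited more than $8\Lambda$ times before $H_s$. This leaves at least $s/4$ heights $k\in[1,s/2]$. For each of them, the time following the last visit to height $k-1$ before $H_s$ is admissible. It is the starting time of $s-k\ge s/2$ bridges which end by time $H_s$. Thus $E^\xi Z\ge cs^2$.

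Let $F_x(\omega):=\sum_yB^\omega_T(x,y)$. By the quenched Markov property,
\[
E^\xi Z\le8\Lambda\,E^\xi\sum_{x\in A}F_x(\omega)\le8\Lambda\Big(E^\xi\sum_{x\in A}F_x(\omega^*)+\sum_{x\in\Z^d}E^\xi|F_x(\omega)-F_x(\omega^*)|\Big).
\]
As $\omega^*$ is independent of $A$ and $|A|\le T$, the first term in the bracket is at most $TU_T$. By Lemmas \ref{lem:resample} and \ref{lem:influence}, the second is at most
\[
\sum_x\sum_zP^\xi(z\in A)\,\iota_T(z-x)\le CT^{3/2}(\ln T)\,U_T .
\]
Hence $s^2\le C\Lambda T^{3/2}(\ln T)U_T$, which is the claim.
\end{proof}

\subsection{Turning around}

For the rest of this section we define
\[
a_0:=120,\qquad a_{i+1}:=\lfloor4a_i/3\rfloor,\qquad T_i:=\Lambda^{a_i},\qquad r:=123(d+4).
\]
We fix $m\ge1$, depending only on $d$, so large that
\begin{equation}\label{eq:m}
a_m/2-4>2r+m,
\end{equation}
and we put $K_1:=a_m+2$ and $L:=\Lambda^{K_1}$. Aiming at a contradiction, we assume that $\Lambda$ is large and that both $e_1$ and $-e_1$ are $(\Lambda,L)$-fast.

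We write $B_i^\omega$, $b_i$, $U_i$ and $\iota_i$ for the quantities $B_T^\omega$, $b_T$, $U_T$ and $\iota_T$ formed with $T=T_i$ and with \emph{downward} bridges. Lemma \ref{lem:entrance}, applied in direction $-e_1$, gives
\begin{equation}\label{eq:Ui}
U_i\ge\Lambda^{-4}\sqrt{T_i},\qquad0\le i\le m .
\end{equation}

Say that a probability measure $p$ on $\Z^d$ is \emph{$\delta$-spread} if $p=p'+p''$ for non-negative measures $p'$ and $p''$ such that $p''$ has mass at most $3/\Lambda$ and $p'(x)\le\delta\,q(x\cdot e_1)$ for some probability measure $q$ on $\Z$. This property is preserved under convolution with any probability measure.

By Lemma \ref{lem:kinks}(a) and (b), the downward bridges from $0$ which are poor or have fewer than $U_i/\Lambda$ pieces have total weight at most $U_i/\Lambda+C\le3U_i/\Lambda$. The remaining ones form a union of classes, each with at least $\kappa^2U_i/\Lambda$ kinks. Lemma \ref{lem:kinks}(c) and \eqref{eq:Ui} now show that
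\begin{equation}\label{eq:spread}
b_i/U_i\text{ is $\delta_i$-spread, where }\delta_i:=C\Lambda^{15/2}T_i^{-3/4}.
\end{equation}

The next lemma lets the walk turn around, at a polynomial cost, in such a way that its position becomes spread.

\begin{lemma}\label{lem:turn}
There is a $\delta_0$-spread probability measure $\nu$ on the sites of height $-1$ such that
\[
P_0\big(H_{-1}\le\Lambda^r,\ X_{H_{-1}}=y\big)\ge\Lambda^{-r}\nu(y)\qquad\text{for all }y.
\]
\end{lemma}

\begin{proof}
Consider the rich downward bridges from $0$ with at least $U_0/\Lambda$ pieces and length at most $\Lambda T_0$. Their discounted weight is at least $(1-3/\Lambda)U_0-2T_0e^{-\Lambda}\ge1$. So for some $1\le h\le\Lambda T_0$, the set $\mathcal B^-$ of those with span $h$ has weight at least $1/(\Lambda T_0)$. It is a union of classes.

Let $\mathcal B^+$ be the set of upward bridges from $0$ with span $h$ and length at most $\Lambda h$. The part of the walk between its last visit to a negative height (if any) and $H_h$ is a bridge of span $h$. As $e_1$ is fast, Lemma \ref{lem:extract} gives $W(\mathcal B^+)\ge\frac12(2\Lambda h+1)^{-d-1}$.

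For $\gamma\in\mathcal B^+$, let $x(\gamma)$ be its last departure site, which has height $h-1$. Choose a pair $\gamma\in\mathcal B^+$, $\gamma'\in x(\gamma)+\mathcal B^-$ with probability proportional to $W(\gamma)W(\gamma')$, and let $\nu$ be the law of the endpoint of $\gamma'$. By Lemma \ref{lem:kinks}(c), it is $\delta_0$-spread.

Given such a pair, let $\alpha$ be the part of $\gamma$ up to its first arrival in $\Dep(\gamma')$, say at $z$; note that $x(\gamma)\in\Dep(\gamma')$. Let $\alpha'$ be the part of $\gamma'$ from its first visit to $z$ onwards. The path $\alpha\alpha'$ starts at $0$, has length at most $\Lambda^r$, and first reaches height $-1$ at its end, which is the endpoint of $\gamma'$. By \eqref{eq:factor}, its weight is $W(\alpha)W(\alpha')$.

We bound the total product weight of the pairs which produce a given path. There are at most $\Lambda h$ ways to split that path into $\alpha$ and $\alpha'$. The $\gamma\in\mathcal B^+$ which begin with $\alpha$ have total weight at most $W(\alpha)$. For each of them, the possible $\gamma'$ consist of a path from $x(\gamma)$ to $z$ of length less than $\Lambda T_0$, followed by $\alpha'$. In every environment, the probabilities of these initial paths sum to at most $\Lambda T_0$. So the possible $\gamma'$ have total weight at most $\Lambda T_0W(\alpha')$. Altogether,
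\[
P_0\big(H_{-1}\le\Lambda^r,\ X_{H_{-1}}=y\big)\ge\frac{W(\mathcal B^+)W(\mathcal B^-)}{\Lambda h\cdot\Lambda T_0}\,\nu(y)\ge\Lambda^{-r}\nu(y),
\]
where we used $h\le\Lambda T_0=\Lambda^{121}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:opposite}}

\begin{proof}
Choose $\xi$ with $P^\xi(H_L\le\Lambda L)>1/2$. For integers $k\in(L/2,L]$ let $\mathcal E_k:=\{H_k\le\Lambda L\}$. A \emph{reversal} is a tuple $(k,t_0,\dots,t_m)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The event $\mathcal E_k$ occurs, $t_0$ is the first time after $H_k$ at which the height is $k-1$, and $t_0\le H_k+\Lambda^r$.
\item For $1\le i\le m$, the path $(X_{t_{i-1}},\dots,X_{t_i})$ is a downward bridge.
\item For $1\le i\le m$, this bridge has length at most $\Lambda T_i$ and at most $\Lambda U_i$ pieces.
\end{enumerate}
We estimate the number $\mathcal N$ of reversals in two ways.

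\smallskip
\emph{Step 1: a deterministic upper bound.} In a reversal one has $t_m\le2\Lambda L$. The maximal height attained by time $t_m$ lies in $[k,k+\Lambda^r]$, so there are at most $\Lambda^r+1$ values of $k$ for a given $t_m$. The value of $k$ determines $t_0$. The path between $t_0$ and $t_m$ is a downward bridge, and $t_1,\dots,t_{m-1}$ are determined by the numbers of its pieces which lie between consecutive times $t_i$. Hence
\begin{equation}\label{eq:upper}
\mathcal N\le CL\Lambda^{r+m}\prod_{i=1}^{m-1}U_i .
\end{equation}

\smallskip
\emph{Step 2: reduction to a product of kernels.} On $\mathcal E_k$ define
\[
S_k:=\sum_{x_0,\dots,x_m}\nu(x_0-X_{H_k})\prod_{i=1}^mB^\omega_i(x_{i-1},x_i).
\]
This is a sum over chains of $m$ downward bridges. Let $S_k'$ be the part coming from chains which obey (iii). Such chains stay at positive heights, since $m\Lambda T_m<L/4$, and so they do not meet the region where $\xi$ is used.

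The variable $S_k'\mathbf 1_{\mathcal E_k}$ is determined by the path up to $H_k$ and the environment below height $k$. The excursion in (i) departs only from heights at least $k$. The quenched Markov property, {\bf(IID)} and Lemma \ref{lem:turn} therefore give
\begin{equation}\label{eq:lower1}
E^\xi\mathcal N\ge\Lambda^{-r}\sum_kE^\xi[S_k';\mathcal E_k].
\end{equation}

The chains violating (iii) are negligible. By \eqref{eq:U}, those with a bridge that is too long contribute at most $me^{-\Lambda}\prod_j(2T_j)$ to $S_k$, in every environment. In the other chains, each bridge starts within distance $2\Lambda L$ of the origin. The bridges from a given site with more than $\Lambda U_i$ pieces have discounted weight at most $U_i(1-1/U_i)^{\Lambda U_i}\le U_ie^{-\Lambda}$. We sum this over the possible starting sites and bound the remaining factors by \eqref{eq:U}. Since all prefactors are polynomial in $\Lambda$, we obtain
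\begin{equation}\label{eq:trunc}
E^\xi[S_k-S_k';\mathcal E_k]\le e^{-\Lambda/2}.
\end{equation}

\smallskip
\emph{Step 3: the trail has little effect on the chains.} We claim that
\begin{equation}\label{eq:lower2}
\sum_kE^\xi[S_k;\mathcal E_k]\ge\frac L8\prod_{i=1}^mU_i .
\end{equation}
Fix $k$, and let $A$, $\mathcal A$ and $\omega^*$ be as in Lemma \ref{lem:resample}, with $\vartheta=H_k\wedge\Lambda L$. For non-negative numbers one has
\[
\prod_iu_i\ge\prod_iu_i^*-\sum_i(u_i^*-u_i)_+\prod_{j\ne i}u_j^* .
\]
We apply this to $u_i=B_i^\omega(x_{i-1},x_i)$ and $u_i^*=B_i^{\omega^*}(x_{i-1},x_i)$.

Given $\mathcal A$, the environment $\omega^*$ has law $\P$, while $\omega$ has fixed values on $A$ and agrees with $\omega^*$ elsewhere. For a fixed sequence $x_0,\dots,x_m$ of non-increasing heights, the pair $(u_i,u_i^*)$ involves only the heights in $(x_i\cdot e_1,\,x_{i-1}\cdot e_1]$. These pairs are therefore conditionally independent. Summing over the sequence, we find on $\mathcal E_k$ that
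\begin{equation}\label{eq:cond}
E^\xi[S_k\mid\mathcal A]\ge\Big(1-\sum_{i=1}^m\sum_xp_{i-1}(x-X_{H_k})\,D_{i,k}(x)\Big)\prod_{i=1}^mU_i ,
\end{equation}
where
\begin{align*}
p_{i-1}&:=\nu*(b_1/U_1)*\dots*(b_{i-1}/U_{i-1}),\\
D_{i,k}(x)&:=U_i^{-1}\sum_yE^\xi\big[\big(B_i^{\omega^*}(x,y)-B^\omega_i(x,y)\big)_+\,\big|\,\mathcal A\big].
\end{align*}

Observe that $D_{i,k}(x)\le1$. For every $k$, the set $A$ is contained in $\bar A:=\{X_t:t<\Lambda L\}$. Thus Lemma \ref{lem:resample} gives a bound which does not depend on $k$:
\[
E^\xi D_{i,k}(x)\le\bar D_i(x):=U_i^{-1}\sum_zP^\xi(z\in\bar A)\,\iota_i(z-x).
\]
By Lemma \ref{lem:influence}, $\sum_x\bar D_i(x)\le C\Lambda L\sqrt{T_i}\ln T_i$.

The measure $p_{i-1}$ is $\delta_{i-1}$-spread, by Lemma \ref{lem:turn} if $i=1$ and by \eqref{eq:spread} otherwise. Let $q$ be the associated measure on $\Z$. Since $X_{H_k}$ has height $k$,
\begin{align*}
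\sum_kE^\xi\Big[\sum_xp_{i-1}(x-X_{H_k})D_{i,k}(x);\mathcal E_k\Big]
&\le\frac{3L}\Lambda+\delta_{i-1}\sum_x\sum_kq(x\cdot e_1-k)\,\bar D_i(x)\\
&\le\frac{3L}\Lambda+CL\Lambda^{17/2}\,T_{i-1}^{-3/4}\sqrt{T_i}\,\ln T_i\ \le\ \frac{4L}\Lambda .
\end{align*}
The last inequality holds because $T_{i-1}^{-3/4}\sqrt{T_i}\le T_{i-1}^{-1/12}\le\Lambda^{-10}$. As $\sum_kP^\xi(\mathcal E_k)\ge L/4$, the claim \eqref{eq:lower2} now follows from \eqref{eq:cond}.

\smallskip
\emph{Step 4: conclusion.} By \eqref{eq:lower1}, \eqref{eq:trunc} and \eqref{eq:lower2},
\[
E^\xi\mathcal N\ge\frac1{16}\Lambda^{-r}L\prod_{i=1}^mU_i .
\]
Comparison with \eqref{eq:upper} gives $U_m\le C\Lambda^{2r+m}$. But $U_m\ge\Lambda^{a_m/2-4}$ by \eqref{eq:Ui}. In view of \eqref{eq:m}, this is a contradiction for $\Lambda$ large.
\end{proof}

\section{Proof of Proposition \ref{prop:bridgesP} (Fast bridges imply $\Pbox$)}\label{sec:bridgesP}

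Throughout this section $\Lambda$ is large, $L=\Lambda^{430}$ and $\beta(L,\Lambda L)\ge1/\Lambda$. We set
\[
j:=L/\Lambda^5,\qquad\ell:=\Lambda^{204}.
\]

\subsection{A family of bridges which rarely meet}

Call a bridge \emph{regular} if its number of pieces lies in $(j,2j]$ and the following holds for every $i$ up to that number: the first $i$ pieces have total length at most $\Lambda^5i$, and they form a rich bridge if $i\ge\Lambda$. A regular bridge has length at most $2L$ and span larger than $j$. Regularity depends only on the class.

\begin{lemma}\label{lem:family}
There is a set $\mathcal B$ of regular bridges from $0$, all of the same span, with $W(\mathcal B)\ge\Lambda^{-5}/8$ and the following property. For every $S\subset\Z^d$ with $|S|=\ell$, the function
\[
w(z):=\frac1\ell\sum_{x\in S}W\big(\{\gamma\in x+\mathcal B:z\in\Dep(\gamma)\}\big)
\]
satisfies $\big(\sum_zw(z)^2\big)^{1/2}\le2\Lambda^{-13}$.
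\end{lemma}

\begin{proof}
Let $T:=\Lambda L$. Since $\beta(h,T)\ge1/\Lambda$ for all $h\le L$, we have $U_T\ge cL/\Lambda$. Hence $f_T^{2j}\ge1/2$ by \eqref{eq:U}. Marking one step of a bridge, and factoring the bridge around the piece which contains that step, we obtain
\begin{equation}\label{eq:mean}
\sum_{\pi\text{ irreducible}}|\pi|e^{-|\pi|/T}W(\pi)=U_T^{-2}\sum_{\gamma\text{ bridge}}|\gamma|e^{-|\gamma|/T}W(\gamma)\le U_T^{-2}\sum_{t\ge0}te^{-t/T}\le C\Lambda^4 ,
\end{equation}
where all paths start at $0$.

Consider independent pieces whose law is the discounted weight divided by $f_T$. By \eqref{eq:mean} and the maximal ergodic inequality, the probability that for some $i$ the first $i$ of them have total length above $\Lambda^5i$ is at most $C/\Lambda$. Together with Lemma \ref{lem:kinks}(a) and (b), this shows that the regular bridges with any given number of pieces in $(j,2j]$ have weight at least
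\[
\tfrac12(1-C/\Lambda)-\sum_{i\ge\Lambda}e^{-\kappa^2i}\ge\tfrac14 .
\]
There are at most $2L$ possible spans. So for one of them, the set $\mathcal B$ of all regular bridges from $0$ with that span has weight at least $j/(8L)=\Lambda^{-5}/8$.

Let $\Gamma(z):=W(\{\gamma\in\mathcal B:z\in\Dep(\gamma)\})$ and
\[
V(k):=\sum_{\gamma\in\mathcal B}W(\gamma)\,\big|\{t<|\gamma|:\gamma_t\cdot e_1=k\}\big| .
\]
To bound $V(k)$, fix the piece containing the step at time $t$, up to translation, and the position of that step in it. The parts of $\gamma$ before and after this piece are then bridges of prescribed spans, and each of them has total weight at most $1$. All pieces of a regular bridge have length at most $T$, so \eqref{eq:mean} gives $V(k)\le C\Lambda^4$. In particular, the sum of $\Gamma$ over the sites of any given height is at most $C\Lambda^4$.

A departure from height $k\ge\Lambda^{84}$ occurs at a time $t\ge k$. By regularity it is preceded by at least $ck/\Lambda^5$ kinks. Applying Lemma \ref{lem:kinks}(c) in each class, we get $\Gamma(z)\le CV(k)(\Lambda^5/k)^{3/2}$ for $z$ of height $k$. Hence
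\[
\sum_{z\cdot e_1\ge\Lambda^{84}}\Gamma(z)^2\le C\Lambda^{8+15/2-42}\le\Lambda^{-26},\qquad\sum_{z\cdot e_1<\Lambda^{84}}\Gamma(z)\le C\Lambda^{88}.
\]
Now $w$ is the convolution of $\Gamma$ with the uniform law on $S$. Young's inequality, applied to the two parts of $\Gamma$ separately, gives $(\sum_zw(z)^2)^{1/2}\le\Lambda^{-13}+C\Lambda^{88}\ell^{-1/2}\le2\Lambda^{-13}$.
\end{proof}

\subsection{The walk quickly finds a good site}

\begin{lemma}\label{lem:trials}
Let $|S|=\ell$ and $\Phi(\omega):=\ell^{-1}\sum_{x\in S}\sum_{\gamma\in x+\mathcal B}P_\omega(\gamma)$. Then $\P(\Phi\le\Lambda^{-7}/2)\le e^{-\Lambda}$.
\end{lemma}

\begin{proof}
Put $\eta:=2\Lambda^{-13}$, and regard $w$ as a measure on $\Z^d$. In the same environment, run $\Lambda^7$ conditionally independent walks, started at independent uniform points of $S$. We observe them one after the other. The observation of a walk ends when it has completed a translate of a path in $\mathcal B$, which we call a success, or when it has made $2L$ steps. It also ends just before any step which would raise the $w$-measure of the departure set of this walk above $\eta$.

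Let $R$ be the union of the departure sets observed in the first $i-1$ trials, so that $w(R)\le(i-1)\eta$. Given these observations, the environment off $R$ is still i.i.d.\ with law $\mu$. The conditional probability of success in trial $i$ is therefore at least the weight, averaged over $x\in S$, of the paths $\gamma\in x+\mathcal B$ with
\[
\Dep(\gamma)\cap R=\emptyset\qquad\text{and}\qquad w(\Dep(\gamma))\le\eta .
\]
The first requirement removes an averaged weight of at most $w(R)$. By Markov's inequality, the second removes at most $\eta^{-1}\sum_zw(z)^2\le\eta$. So each trial succeeds with conditional probability at least $\Lambda^{-5}/8-\Lambda^7\eta\ge\Lambda^{-5}/16$.

Given $\omega$, each walk begins with a translate of a path in $\mathcal B$ with probability $\Phi(\omega)$. Hence
\[
\E\big[(1-\Phi)^{\Lambda^7}\big]\le\exp\{-\Lambda^2/16\}.
\]
On $\{\Phi\le\Lambda^{-7}/2\}$ the integrand is at least $1/2$, and the lemma follows.
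\end{proof}

\begin{definition}[Good sites]
A site $z$ is \emph{good} with respect to $\omega$ if, with $P_{z,\omega}$-probability at least $\Lambda^{-217}$, the walk gains height at least $j/2$ within $2L$ steps, and does so before reaching height $z\cdot e_1-\ell$.
\end{definition}

\begin{lemma}\label{lem:good}
For every $x$, the $P_x$-probability that none of the first $\ell$ distinct sites visited by the walk is good is at most $e^{-\Lambda}$.
\end{lemma}

\begin{proof}
Let $S$ be a connected set of $\ell$ sites, so that the heights in $S$ differ by less than $\ell$. For $z\in S$ and a direction $e$, consider the $P_{z+e,\omega}$-probability of reaching a height of at least $z\cdot e_1+j/2$ in fewer than $2L$ steps, without visiting $S$ or height $z\cdot e_1-\ell$. Let $Q_S(\omega)$ be the maximum of these probabilities over $z$ and $e$. It depends only on the environment off $S$.

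Let $y\in S$ and $\gamma\in y+\mathcal B$. After its first $\ell$ pieces, $\gamma$ stays above $S$. Its last visit to $S$, at $z$ say, therefore occurs before time $\Lambda^5\ell=\Lambda^{209}$. From the next step on, it realises the event in the definition of $Q_S$, because it stays above height $z\cdot e_1-\ell$ and ends above height $z\cdot e_1-\ell+j$. Decomposing according to the time and place of this last visit gives $\Phi\le\Lambda^{209}Q_S$. By Lemma \ref{lem:trials},
\[
\P\big(Q_S\le\Lambda^{-216}/2\big)\le e^{-\Lambda}.
\]
If $Q_S>\Lambda^{-216}/2$, then $\kappa Q_S\ge\Lambda^{-217}$, so $S$ contains a good site whatever the environment on $S$ may be.

Now stop the walk on its arrival at its $\ell$-th distinct site. If the stopped path is $\gamma$, with range $S$, then $P_\omega(\gamma)$ is independent of $Q_S$. The probability in question is thus at most $\sum_\gamma W(\gamma)e^{-\Lambda}=e^{-\Lambda}$.
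\end{proof}

\subsection{Proof of Proposition \ref{prop:bridgesP}}

\begin{proof}
Choose an even $N\in[j/8,j/4]$; then $c_0<N\le L$. Let $\mathcal G$ be the set of environments in which, from every site of $\mathcal D_N$, the quenched probability of finding a good site among the first $\ell$ distinct sites is at least $1/2$. By Lemma \ref{lem:good} and Markov's inequality, $\P(\mathcal G^c)\le2|\mathcal D_N|e^{-\Lambda}$.

Fix $\omega\in\mathcal G$ and a starting point $x$ as in Definition \ref{def:P}. We divide the walk into rounds. In each round the walk runs until it is at a good site or has visited $\ell$ distinct sites. If it is then at a good site $z$, it continues until it has gained height at least $j/2$ from $z$, or has reached height $z\cdot e_1-\ell$, or has made $2L$ further steps. The round is \emph{successful} if it ends with that gain. By the strong Markov property, a round which starts in $\mathcal D_N$ is successful with conditional probability at least $\Lambda^{-217}/2$.

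At all times during a round, the walk is at most $2\ell$ below the starting height of that round, and within distance $\ell+2L$ of its starting point. During the first $n:=\lfloor N/(4\ell)\rfloor$ rounds it therefore stays at heights at least $N/3-N/2$, and within distance $n(\ell+2L)\le N^3$ of $x$. So in these rounds it can leave $\mathcal D_N$ only through $\{y\cdot e_1=N\}$. A successful round among them forces it to leave, because $j/2\ge2N$. Since $n\ge c\Lambda^{221}$, the averaged probability of not leaving through $\{y\cdot e_1=N\}$ is at most
\[
2|\mathcal D_N|e^{-\Lambda}+\exp\{-n\Lambda^{-217}/2\}\le\big(2|\mathcal D_N|+1\big)e^{-\Lambda}.
\]
Both $N$ and $|\mathcal D_N|$ are polynomial in $\Lambda$. For $\Lambda$ large the right-hand side is thus less than $N^{-15d-6}$, which is $\Pbox$ at scale $N$.
\end{proof}

\end{document}
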